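\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[mathscr]{euscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{asser}[theorem]{Assertion}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ms}[1]{{\mathscr #1}}
\newcommand{\e}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[The pre-factor of the stationary state]
{The pre-factor of the stationary state of non-reversible diffusions in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain sharp asymptotics for the stationary density of a small random perturbation of a generic Morse--Smale flow on the $d$-dimensional torus. In dimension two, this covers a generic smooth drift. On an open set of full measure, the density is equivalent to $F(x,\log \e^{-1})\,\e^{\alpha}\,e^{-V(x)/\e}$, where $V$ is the quasi-potential. The exponent $\alpha$ takes finitely many values, which we compute from the Lyapunov exponents of the equilibria and cycles met by the optimal paths. The amplitude $F$ solves a transport equation and is quasi-periodic in its second variable. The exponent can be irrational and arbitrarily large, so that the usual WKB ansatz fails on open sets on which $V$ is smooth.
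\end{abstract}

\maketitle

\section{Introduction}

The potential theoretic approach to the metastability of diffusions \cite{begk,lms,lees} starts from an explicit invariant measure. For a general drift $b$, the stationary density $m_\e$ of
\begin{equation}\label{sde}
dX(t)\;=\;b(X(t))\,dt\;+\;\sqrt{2\e}\,dW_t
\end{equation}
is not explicit. The theory of Freidlin and Wentzell \cite{fw} shows that $-\e\log m_\e$ converges to a quasi-potential $V$, but gives no further information on the pre-factor $m_\e\, e^{V/\e}$.

On the circle, Landim and Seo \cite{ls} computed the pre-factor from an integral formula of Faggionato and Gabrielli \cite{fg}. When the zeros of $b$ are non-degenerate there are two regimes: the pre-factor has order $\e^{-1/2}$ in the valleys, and order $1$ on certain intervals lying behind the unstable equilibria. They raised the question of its behavior in higher dimensions, where no such formula is available, and regarded this change of scale as a sign of its difficulty.

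The first main result of this article, Theorem \ref{t1}, answers the question for generic Morse--Smale drifts on $\bb T^d$. There may be any number of attractors, saddles and closed orbits, and no regularity of $V$ is assumed. Up to a closed null set, the torus is divided into finitely many open regions $\ms R_z$, indexed by the last equilibrium or closed orbit $z$ visited by the optimal path. On $\ms R_z$,
\begin{equation*}
m_\e(x)\;=\;[1+o(1)]\,F(x,\log\e^{-1})\;\e^{\alpha(z)}\,e^{-V(x)/\e}\;,
\end{equation*}
with an explicit exponent $\alpha(z)$. Theorem \ref{t2} shows that the hypotheses are generic. On $\bb T^2$, they hold for a residual set of smooth drifts.

The second main result, Theorem \ref{t3}, shows that the half-integer exponents of \cite{ls} are a feature of dimension one. For instance, if a planar drift has a stable zero as its only attractor, and $z$ is a saddle with eigenvalues $\lambda_+$, $-\lambda_-$ which is reached directly from it, then
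\begin{equation*}
\alpha(z)\;=\;\max\{1,\lambda_+/\lambda_-\}\;-\;3/2\;.
\end{equation*}

The mechanism is the following. An optimal path to $\ms R_z$ spends an infinite time at $z$. Spending only a time $t$ there costs an extra action of order $e^{-\kappa t}$, where $\kappa$ is the slowest rate at $z$. On the other hand, the probability of staying that long is of order $e^{-\Lambda t}$, where $\Lambda$ is the sum of the unstable rates. The two effects balance at $t=\kappa^{-1}\log\e^{-1}$, which produces a factor $\e^{\Lambda/\kappa}$. To prove this we need an estimate of the transition kernel near $z$ which is sharp on logarithmic time scales. We also have to handle optimal paths which reach one saddle, follow the flow to another one, and only then move against the flow again. Such paths are not excluded by our hypotheses, and they come in non-compact families.

Let us describe earlier work. For a globally attracting equilibrium, the expansion $m_\e\sim F\e^{-d/2}e^{-V/\e}$ was proved on regions where $V$ is smooth by Sheu \cite{sh2}, Day \cite{d1} and Mikami \cite{mi}; see \cite{dd} for the regularity of $V$. Bouchet and Reygner \cite{br} based their formal Eyring--Kramers formula on this expansion. It has recently been established for drifts $b=-\nabla f+\ell$ with $f$ smooth and $\ell\cdot\nabla f=0$, for one well in \cite{lmn}, and for two wells in \cite[Theorem 2.1]{ne} and the companion paper quoted there. For these drifts $V$ is globally smooth and the exponent is $-d/2$ everywhere. Graham and T\'el \cite{gt} argued that such smoothness is exceptional. By formal methods, Maier and Stein found in the plane the wedge of points reached through a saddle \cite{ms3}, as well as anomalous and oscillating pre-factors for exit times \cite{ms1,ms2}. The periodicity in $\log\e$ of the exit law through an unstable cycle is studied in \cite{d2,bg}. To our knowledge, the pre-factor of the stationary state of a generic drift in dimension $d\ge2$ had not been determined in the regions reached through a saddle, a source or a non-attracting cycle.

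Several of our tools are borrowed. The Feynman--Kac formula along backward characteristics is the method of \cite{sh2,d1}. The idea of crossing a hyperbolic point by integrating a time-dependent WKB solution comes from semiclassical analysis, where it is due to Helffer and Sj\"ostrand \cite{hs} and to Bony, Fujii\'e, Ramond and Zerzeri \cite{bfrz}. Formula \eqref{expl} is a real counterpart of the transition operator of \cite{bfrz}. The boundary value problem of Lemma \ref{l-arc} is of the type introduced by Shilnikov \cite{shi}.

Sections \ref{s2} and \ref{s3} contain the hypotheses and the results. Section \ref{s4} is devoted to the local analysis, and Section \ref{s5} to estimates at the exponential scale. In Section \ref{s6} we compute the Green function across one or several saddles. Theorem \ref{t1} is proved in Section \ref{s7}, and Theorems \ref{t2} and \ref{t3} in Section \ref{s8}.

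\section{The model}\label{s2}

\subsection{The drift}
Let $d\ge2$ and let $b$ be a $C^\infty$ vector field on $\bb T^d$. The generator of \eqref{sde} and its adjoint for the Lebesgue measure are
\begin{equation*}
L_\e u\;=\;\e\Delta u+b\cdot\nabla u\;,\qquad L^\dagger_\e u\;=\;\e\Delta u-\dv(bu)\;.
\end{equation*}
The stationary state is denoted by $\mu_\e(dx)=m_\e(x)\,dx$. Our first hypothesis is:

\smallskip\noindent({\bf H1}) The drift is Morse--Smale. That is, its non-wandering set $Z$ is a finite union of hyperbolic zeros and hyperbolic closed orbits, called \emph{critical elements}, whose stable and unstable manifolds $W^s(z)$, $W^u(z')$ meet transversally.
\smallskip

Write $z\succ z'$ if $z\ne z'$ and $W^u(z)\cap W^s(z')\neq\varnothing$. This is a strict partial order \cite{pm}. Attracting critical elements are called attractors, and are denoted by $a$, $a'$.

A critical element $z$ has $n(z)=d-\dim z$ \emph{exponents}. For a zero, they are the eigenvalues of $Db(z)$. For a closed orbit of period $T_z$, they are the logarithms of the eigenvalues of the linearized Poincar\'e map, divided by $T_z$; such an exponent is called real if the eigenvalue is positive. Let $k(z)$ be the number of exponents with positive real part, and $\Lambda(z)$ the sum of these real parts. Let $\lambda_+(z)$ be the smallest positive real part and $-\lambda_-(z)$ the largest negative one, with $\lambda_\pm=\infty$ if there is none. Set $\kappa=\min\{\lambda_+,\lambda_-\}$.

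The strong unstable manifold $W^{uu}(z)\subset W^u(z)$ consists of the orbits whose distance to $z$ is $o(e^{\lambda_+t})$ as $t\to-\infty$. The manifold $W^{ss}(z)$ is defined symmetrically.

\smallskip\noindent({\bf H2}) Let $z$ be a critical element which is not an attractor. Then $\lambda_+\ne\lambda_-$. Each of the real parts $\lambda_+$, $-\lambda_-$, if finite, comes from one simple eigenvalue or from one simple conjugate pair. For $z'\neq z$, $W^{uu}(z)$ is transversal to $W^s(z')$, and $W^{ss}(z)$ to $W^u(z')$.

\subsection{The quasi-potential}
The action of a path is $I(\gamma)=\frac14\int|\dot\gamma-b(\gamma)|^2dt$. Let $\Phi(x,y)$ be its infimum over all paths from $x$ to $y$, and $\Phi_T(x,y)$ its minimum over those of duration at most $T$. The function $\Phi$ is Lipschitz and vanishes on $z\times z$, so that $\Phi(z,y)$ and $\Phi(x,z)$ are well defined.

An $a$-tree is a spanning tree on the set of attractors, oriented towards $a$. Its cost is the sum of $\Phi$ over its edges. Let $\ms T(a)$ be the least cost of an $a$-tree, and call \emph{optimal} the $a$-trees which attain it. Set
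\begin{equation*}
V(a)\;=\;\ms T(a)-\min_{a'}\ms T(a')\;,\qquad V(x)\;=\;\min_a\,\{V(a)+\Phi(a,x)\}\;.
\end{equation*}
By \cite[Chapter 6, \S4]{fw} and Harnack's inequality,
\begin{equation}\label{ldp}
-\,\e\log m_\e\;\to\;V\quad\text{uniformly on }\bb T^d\;.
\end{equation}
(The hypothesis of \cite{fw} on equivalence classes is checked in \eqref{loop}.)

\subsection{Instantons}
Let $H(x,p)=|p|^2+b(x)\cdot p$. A \emph{characteristic} is a solution of
\begin{equation*}
\dot\gamma\;=\;b(\gamma)+2p\;,\qquad \dot p\;=\;-Db(\gamma)^{\mathsf T}p\;,\qquad H(\gamma,p)\;=\;0\;,
\end{equation*}
considered up to time translation. Its action is $\int|p|^2dt$. Either $p\equiv0$, and $\gamma$ is an orbit of $b$, or $p$ never vanishes. The characteristics which converge to $z\times\{0\}$ as $t\to\mp\infty$ form an immersed $d$-dimensional Lagrangian manifold $\ms L_\pm(z)$ (cf. Lemma \ref{l-arc}). An \emph{instanton} from $z$ to $z'$ is a characteristic in $\ms L_+(z)\cap\ms L_-(z')$ with $p\ne0$ and action $\Phi(z,z')$.

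A characteristic which converges to $z$ as $t\to\pm\infty$ is \emph{slow} at this end if $z$ is an attractor, or if
\begin{equation*}
\dist(\gamma(t),z)\asymp e^{-\kappa(z)|t|}\qquad\text{and, when $\lambda_\pm(z)<\infty$,}\qquad |p(t)|\asymp e^{-\lambda_\pm(z)|t|}\;.
\end{equation*}
We shall see that the upper bounds always hold.

\smallskip\noindent({\bf H3}) There are finitely many instantons. Each one is slow at both ends, and along it $\ms L_+(z)$ and $\ms L_-(z')$ meet transversally in $\{H=0\}$.

\subsection{Classical estimates}
We write $u\preceq e^{-\psi/\e}$ if $\e\log|u|\le-\psi+o(1)$, uniformly on the set considered. The letters $c$, $C$ denote positive constants. Let $p_t(x,y)$ be the transition density of \eqref{sde}. We use four standard facts.

\smallskip\noindent(E1) After a dilation of space and time by $\e^{-1}$, our equations have bounded coefficients. Harnack's inequality and gradient estimates therefore hold on balls of radius $\e$. In particular, upper bounds on a positive solution $u$ extend to $\e\nabla u$. If $u=[1+o(1)]Ae^{-\psi/\e}$, with $\log A$ equicontinuous and $\psi$ bounded in $C^2$, then $\e\nabla u=-[\nabla\psi+o(1)]\,u$.

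\smallskip\noindent(E2) Away from the diagonal, $\int_0^Tp_t(x,y)\,dt\preceq e^{-\Phi_T(x,y)/\e}$. This follows from the large deviations upper bound and (E1).

\smallskip\noindent(E3) Suppose that the path of least action from $x$ to $y$ in time $t$ is unique and non-degenerate, with action $S_t(x,y)$. Then $\e^{d/2}e^{S_t/\e}p_t$ converges to a positive smooth function, uniformly near $(t,x,y)$ \cite{ki,sh1}. The limit is the same for the diffusion killed outside an open set containing this path.

\smallskip\noindent(E4) Outside an event of probability $O(\exp\{-\e^{-1/4}\})$, the increments of $\sqrt{2\e}\,W$ over all intervals of length at most $1$ in $[0,\e^{-2}]$ are bounded by $\e^{1/3}$.

\section{Main results}\label{s3}

\subsection{The exponents}
If $z$ is not an attractor and $z\succ z'$, set
\begin{equation}\label{beta}
\begin{aligned}
\beta(z,z)\;&=\;\frac{\Lambda(z)}{\kappa(z)}+\frac{\dim z-1}2\;,\\
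\beta(z,z')\;&=\;\frac{\Lambda(z)}{\lambda_+(z)}+\frac{\Lambda(z')}{\lambda_-(z')}+\frac{k(z')-k(z)+\dim z'-1}{2}\;\cdot
\end{aligned}
\end{equation}
A \emph{chain} from an attractor $a$ to a critical element $z$ is a sequence of $N\ge0$ instantons $\gamma_i$, from $z'_{i-1}$ to $z_i$, of total action $\Phi(a,z)$, where $z_0'=a$, $z_N'=z$, and $z_i=z_i'$ or $z_i\succ z_i'$ for each $i$. Let $\beta_*(a,z)$ be the minimum of $\sum_i\beta(z_i,z_i')$ over these chains.

Give the edge $a'\to a''$ the weight $\beta_*(a',a'')+[n(a'')-n(a')]/2$, and let $\omega_0(a)$ be the least total weight of an optimal $a$-tree. Finally, set
\begin{equation}\label{alpha}
\begin{aligned}
\omega(a)\;&=\;\omega_0(a)-\min\{\omega_0(a'):V(a')=0\}\;,\\
\alpha(z)\;&=\;\min\big\{\,\omega(a)-n(a)/2+\beta_*(a,z)\;:\;V(a)+\Phi(a,z)=V(z)\,\big\}\;.
\end{aligned}
\end{equation}

\subsection{Sharp asymptotics}
A \emph{ray} to a point $x\notin Z$ is a characteristic on $(-\infty,0]$, contained in some $\ms L_+(z)$, such that $\gamma(0)=x$ and $V(x)=V(z)+I(\gamma)$. A point of $\ms L_+(z)$ is \emph{conjugate} if it is a critical point of the projection $\ms L_+(z)\to\bb T^d$. We call $x$ \emph{regular} if it has a unique ray, this ray is slow, and its endpoint is not conjugate. Let $\ms R_z$ be the set, possibly empty, of the regular points whose ray issues from $z$.

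Let $\tau_1,\dots,\tau_j$ be the finite numbers among the $\lambda_\pm(z)T_z$, where $z$ runs over the non-attracting closed orbits. An \emph{amplitude} is a function which, locally in $x$, has the form $F(x,s)=\widehat F(x,s/\tau_1,\dots,s/\tau_j)$, with $\widehat F$ continuous, positive and $1$-periodic in its last $j$ variables. If all closed orbits are attractors, amplitudes do not depend on $s$.

\begin{theorem}\label{t1}
Assume {\rm({\bf H1})--({\bf H3})}. The sets $\ms R_z$ are open, their union has full Lebesgue measure, and $V$ is smooth on them. There is an amplitude $F$ such that, uniformly on compact subsets of $\ms R_z$,
\begin{equation}\label{main}
m_\e(x)\;=\;[1+o(1)]\,F(x,\log\e^{-1})\;\e^{\alpha(z)}\,e^{-V(x)/\e}\;.
\end{equation}
Along the orbits of $b+2\nabla V$ in $\ms R_z$, we have $\frac d{dt}\log F=-(\dv b+\Delta V)$.
\end{theorem}

The proof determines $F$ by a finite recursion; the simplest case is written out in Remark \ref{r-expl}. The theorem says nothing about the null set of non-regular points. From now on $s=\log\e^{-1}$, and we write $u\simeq\e^\alpha e^{-\psi/\e}$ if $u=[1+o(1)]F(\cdot,s)\,\e^\alpha e^{-\psi/\e}$ locally uniformly, for some amplitude $F$.

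\begin{theorem}\label{t2}
In the open set of Morse--Smale drifts, with the $C^\infty$ topology, there is a residual subset on which {\rm({\bf H2})} and {\rm({\bf H3})} hold, and each ordered pair of critical elements is joined by at most one instanton.
\end{theorem}

Morse--Smale drifts are dense on $\bb T^2$ by Peixoto's theorem \cite{pm}. Hence \eqref{main} holds for a residual set of smooth drifts on $\bb T^2$.

\subsection{Anomalous exponents}
Suppose that the only attractor $a$ is a zero, and that the only chain from $a$ to $z$ is an instanton ending at $z$. Then
\begin{equation}\label{simple}
\alpha(a)\;=\;-\,\frac d2\;,\qquad\alpha(z)\;=\;\frac{\Lambda(z)}{\kappa(z)}-\frac{d+1}2+\frac{\dim z}{2}\;\cdot
\end{equation}
For $d=1$ these formulas give the exponents $-1/2$ and $0$ of \cite{ls}, and $\ms R_z$ corresponds to a saddle interval. For $d\ge 2$, the ratio $\Lambda/\kappa$ varies with the drift.

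\begin{theorem}\label{t3}
Let $d\ge2$ and $\alpha_0>0$. There is a non-empty open set of smooth drifts on $\bb T^d$, with one attractor and no closed orbit, whose generic element has the following property. For some irrational $\alpha>\alpha_0$, the function $\e^{-\alpha}\,m_\e\,e^{V/\e}$ has a positive finite limit on a non-empty open set.
\end{theorem}

Hypotheses ({\bf H1})--({\bf H3}) are in force until the end of Section \ref{s7}.

\section{The neighborhood of a critical element}\label{s4}

Fix a critical element $z$, which we omit from the notation, and a tubular neighborhood $U$ of $z$ of small radius $r$. This section uses only hyperbolicity and the conditions on the exponents in ({\bf H2}).

\subsection{The cylinder}
To treat zeros and closed orbits together, we work on $\ms C=\{(\theta,\xi)\in\bb R\times\bb R^n:|\xi|<r\}$. If $z$ is a closed orbit, $\ms C$ is the universal cover of $U$, $\theta$ is the time along $z$, $\xi$ are periodic normal coordinates, and we set $\bb G=T_z\bb Z$. If $z$ is a zero, $\ms C=\bb R\times U$, $\theta$ is time, and $\bb G=\bb R$. In this case we add $\partial_\theta$ to the derivative $b\cdot\nabla$ and $p_\theta$ to $H$.

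In both cases the drift is $\partial_\theta$ on the axis $\{\xi=0\}$, and $\bb G$ acts by translations $y\mapsto y+t$ of $\theta$. Let $g$ be the Green function of the lifted diffusion, killed at the boundary of $\ms C$. The Green function of $U$ is
\begin{equation}\label{GU}
G_U(x,y)\;=\;\int_{\bb G}g(x,y+t)\,dt\;,
\end{equation}
where $dt$ is the Lebesgue or the counting measure. We write $\ell=\theta_y-\theta_x$.

Let $\pi$ be the momentum conjugate to $\xi$. Near $p=0$, the equation $H=0$ reads $p_\theta=-h(\theta,\xi,\pi)$, where $h(\theta,\xi,0)=0$ and
\begin{equation*}
h\;=\;\pi\cdot M(\theta)\xi+\pi\cdot\Sigma(\theta)\pi+O\big((|\xi|+|\pi|)^3\big)\;.
\end{equation*}
Here $\Sigma$ is positive definite, and $\xi'=M\xi$ is the linearized flow of $b$, whose invariant bundles we denote by $E^s$, $E^u$. We call \emph{arcs} the small orbits of the Hamiltonian $h$, with $\theta$ as time. The action of an arc is $\int(\pi\cdot d\xi-h\,d\theta)$, and coincides with the action $I$ of its projection.

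\begin{lemma}\label{l-arc}
The following holds if $r$ is small.
\begin{enumerate}
\item Over $U$, the local parts of $\ms L_\pm$ are the graphs of $\pm\nabla\phi_\pm$, where $\phi_\pm\ge0$ is the action of the corresponding half characteristic. The function $\phi_+$ vanishes on $W^u_{\rm loc}$, and its Hessian on $z$ is positive definite on $E^s$. The symmetric statement holds for $\phi_-$, and $\partial^2_\xi(\phi_++\phi_-)>0$. Let $b_\pm=b\pm2\nabla\phi_\pm$. The exponents of $b_+$ (resp. $b_-$) are obtained from those of $b$ by changing the sign of the stable (resp. unstable) ones.
\item Two points $x,y\in\ms C$ with $\ell\ge1/2$ are joined by a unique arc. It has size $O(|\xi_x|+|\xi_y|)$, and along it
\begin{equation}\label{decay}
|\xi|+|\pi|\;\le\;C\,r\,e^{-c(\theta-\theta_x)}+C\,|\xi_y|\,e^{-c(\theta_y-\theta)}\;.
\end{equation}
Its first half is $O(e^{-c\ell})$-close to the orbit in $\ms L_-$ through $x$, and its second half to the orbit in $\ms L_+$ through $y$. Its action $S(x,y)$ solves $H(y,d_yS)=0$, and
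\begin{equation*}
\rho_1(x,y)\;:=\;S(x,y)-\phi_-(x)-\phi_+(y)
\end{equation*}
is $O(e^{-c\ell})$, together with each of its derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
The linearization of the flow of $h$ along the axis satisfies
\begin{equation*}
\xi'=M\xi+2\Sigma\pi\;,\qquad\pi'=-M^{\mathsf T}\pi\;,\qquad(\xi\cdot\pi)'=2\,\pi\cdot\Sigma\pi\;.
\end{equation*}
It is hyperbolic, its exponents being those of $z$ and their opposites. By the last identity, if $\xi\cdot\pi$ vanishes at both ends of a finite or infinite interval, then $\pi\equiv0$. Hence the stable and unstable bundles are graphs over $\xi$. On the unstable one, $\xi\cdot\pi\ge0$, with equality only on $E^u\times\{0\}$, and symmetrically on the stable one. The stable manifold theorem now gives (1): the invariant manifolds are Lagrangian graphs containing the axis, and hence graphs of exact forms.

By the same identity, the linear problem with $\xi$ prescribed at both ends is uniquely solvable. Its inhomogeneous version has an inverse bounded in the supremum norm, uniformly in $\ell\ge1/2$. For bounded $\ell$ this follows by compactness. As $\ell\to\infty$, the boundary conditions decouple into one on the stable bundle and one on the unstable bundle, and both bundles are graphs. The implicit function theorem yields the arc, with uniform bounds on its derivatives in $(x,y)$. The differential of $S$ is given by the momenta at the two ends. Thus $S$ solves the Hamilton--Jacobi equation and has bounded derivatives.

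Let $M_+$ be the analogue of $M$ for $b_+$. Since $\ms L_+$ is invariant, $q=\pi-\partial_\xi\phi_+$ solves
\begin{equation}\label{qeq}
q'\;=\;\big[-M_+^{\mathsf T}+O(|\xi|+|\pi|)\big]\,q\;,
\end{equation}
and so decays exponentially from $x$ onwards. Likewise $\tilde q=\pi+\partial_\xi\phi_-$ decays exponentially from $y$ backwards. As $|\tilde q-q|\asymp|\xi|$, we get \eqref{decay}. The arc solves the equation of $b_-$ up to $O(|\tilde q|)$ and that of $b_+$ up to $O(|q|)$, which gives the claim on its two halves. Finally, $d\rho_1$ is bounded by the values of $q$ at $y$ and of $\tilde q$ at $x$, and $\rho_1=0$ if both points lie on the axis. Hence $\rho_1=O(e^{-c\ell})$. Its derivatives are estimated by interpolation on a slightly larger cylinder.
\end{proof}

\subsection{The Green function of the cylinder}
Fix a thinner cylinder $\ms C'$, lying over $U'\subset U$, such that the arcs joining its points stay in $\{|\xi|\le r/2\}$.

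\begin{proposition}\label{p-ker}
There are positive continuous functions $A_\pm$ on $\ms C'$, with $A_\pm(x+t)=e^{\mp\Lambda t}A_\pm(x)$ for $t\in\bb G$, such that, uniformly in $x,y\in\ms C'$,
\begin{align}
g(x,y)\;&\le\;C\,\e^{-n/2}\,e^{-(\Lambda-\delta)\ell}\,e^{-S(x,y)/\e}&&\text{for }\ell\ge1\;,\label{k1}\\
g(x,y)\;&=\;[1+o(1)]\,\e^{-n/2}A_-(x)A_+(y)\,e^{-S(x,y)/\e}&&\text{as }\ell\to\infty\,,\ \ell\le s^2\;.\label{k2}
\end{align}
Here $\delta=O(r)$. Moreover, for each $\ell_0$ there is $T$ such that, away from the diagonal of $U'\times U'$,
\begin{equation}\label{k3}
\int_{t\in\bb G,\ \ell+t\le\ell_0}g(x,y+t)\,dt\;\preceq\;e^{-\Phi_T(x,y)/\e}\;.
\end{equation}
\end{proposition}

\begin{proof}
For a zero, \eqref{k3} is (E2). For a closed orbit, the drift of $\theta$ is $1+O(r)+O(\e)$. Hence the probability of being in $\ms C$ at a large time $u$, with $\theta$ increased by less than $\ell_0+1$, is at most $e^{-cu/\e}$. Thus \eqref{k3} follows from (E1) and (E2).

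Fix $x$ and let $\Theta(y)=\e^{n/2}g(x,y)e^{S(x,y)/\e}$. On $\{\ell=1\}$, $\Theta$ is bounded, and it converges to a positive continuous function wherever the arc stays inside $\ms C$. For a zero this is (E3), because the path along the axis is a unique non-degenerate minimizer and $r$ is small. For a closed orbit, $g$ is the time integral of the transition density. Times outside a small neighborhood of $1$ contribute $O(e^{-c/\e})$ with $c$ independent of $r$, which is negligible since $S=O(r^2)$. For the other times we use (E3) and Laplace's method in the time variable. This gives the factor $\e^{-(d-1)/2}$. The minimum in time is non-degenerate because it is so on the axis, where $b\neq0$.

On $\{\ell>1\}$ the Hamilton--Jacobi equation gives
\begin{equation}\label{fk}
\e\Delta\Theta-(b+2\nabla S)\cdot\nabla\Theta-(\dv b+\Delta S)\,\Theta\;=\;0\;.
\end{equation}
Let $Y$ be the diffusion with drift $-(b+2\nabla S)$, killed at the lateral boundary, and let $\sigma$ be its hitting time of $\{\ell=1\}$. Exhausting $\ms C$ by bounded cylinders, we obtain
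\begin{equation}\label{fk2}
\Theta(y)\;=\;\bb E_y\Big[\Theta(Y_\sigma)\,\exp\Big\{-\int_0^\sigma(\dv b+\Delta S)(Y_u)\,du\Big\}\Big]\;.
\end{equation}
By Lemma \ref{l-arc}, $\dv b+\Delta S=c_0(\theta)+O(|\xi|)+O(e^{-c\ell})$, where $c_0$ is the value of $(\dv b+\dv b_+)/2$ on the axis. The mean of $c_0$ is $\Lambda$. Moreover, $(b+2\nabla S)\cdot\nabla\theta=1+O(r)$. Hence
\begin{equation*}
\exp\Big\{-\int_{\theta_x}^{\theta}\big(c_0(\theta')-\delta-Ce^{-c(\theta'-\theta_x)}\big)\,d\theta'\Big\}
\end{equation*}
is a supersolution of \eqref{fk} for some $\delta=O(r)$ and all small $\e$. This proves \eqref{k1}. In the same way, the second moment of the variable in \eqref{fk2} is at most $Ce^{C\ell}$. For $\ell\le s^2$, the Cauchy--Schwarz inequality therefore allows us to discard the exceptional event of (E4).

For large $\ell$, the flow of $-(b+2\nabla S)$ contracts $\xi$ exponentially. Its differential is thus bounded uniformly in time. It follows that $Y$ stays within $Cs^2\e^{1/3}$ of the backward orbit of $y$, which is the arc from $x$ to $y$. Up to a factor $1+o(1)$, we may therefore replace $Y$ by this arc in \eqref{fk2}. Use $\theta$ as the variable of integration and subtract $c_0(\theta)$ from the integrand. By Lemma \ref{l-arc}, as $\ell\to\infty$, the integral over the first half of the arc converges to a continuous function of $x$, and that over the second half to a continuous function of $y$. The factor $\Theta(Y_\sigma)$ converges to a function of $x$, and $\exp\{-\int c_0\,d\theta\}$ factorizes. This proves \eqref{k2}.
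\end{proof}

We take $r$ so small that $\delta<\Lambda$ if $z$ is not an attractor.

\subsection{The excess of action}
Suppose that $z$ is not an attractor. We need the leading term of $\rho_1$, and also the cost of reaching the vicinity of $W^u$ with a free stable coordinate.

Call \emph{fibers} the affine discs in $\{\theta=\text{const}\}$ which are parallel to $E^s(\theta)$. The function $\phi_+$ is uniformly convex on them. Hence, for $y\in W^u_{\rm loc}$ and large $\ell$, $S(x,\cdot)$ has a unique minimizer $y^*$ on the fiber through $y$, and $y^*-y=O(e^{-c\ell})$ together with its derivatives. Set $\rho_2(x,y)=S(x,y^*)-\phi_-(x)$. We treat the following two cases together.
\begin{center}
\begin{tabular}{c|ccccc}
 & $\rho$ & range $\ms W$ of $y$ & $\nu$ & $\widetilde M$ & $q$\\ \hline
Case 1 & $\rho_1$ & $\ms C'$ & $\kappa$ & $M_+$ & $\pi-\partial_\xi\phi_+$\\
Case 2 & $\rho_2$ & $\ms C'\cap W^u_{\rm loc}$ & $\lambda_+$ & $M$ & $\pi$
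\end{tabular}
\end{center}
In both cases $b_+$ is tangent to $\ms W$, and $q$ solves \eqref{qeq} with $\widetilde M$ in place of $M_+$.

Consider the solutions of $\xi'=\widetilde M\xi$ in the Floquet bundle with real part $\nu$, and those of $q'=-\widetilde M^{\mathsf T}q$ in the bundle with real part $-\nu$. By ({\bf H2}), they form two spaces of dimension $1$ or $2$. These are dual for the pairing $q\cdot\xi$, which does not depend on $\theta$. By variation of constants, there are unique such solutions $\zeta_y$ and $\eta_x$ for which
\begin{align*}
\xi(\theta)&=\zeta_y(\theta)+o(e^{\nu\theta})&&\text{as $\theta\to-\infty$, along the orbit of $b_+$ through $y\in\ms W$,}\\
q(\theta)&=\eta_x(\theta)+o(e^{-\nu\theta})&&\text{as $\theta\to+\infty$, along the orbit in $\ms L_-$ through $x$.}
\end{align*}
The derivatives of these orbits in $y$ and $x$ decay exponentially, so the same argument applies to the differentiated equations. Thus $\zeta$ and $\eta$ are smooth. On the axis their differentials are computed from the linearized system, and are onto. So both maps are submersions if $\ms C'$ is thin enough.

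The zero set of $\zeta$ in Case 2 is $W^{uu}_{\rm loc}$. A characteristic in $\ms L_-$ is slow exactly when $\eta\ne0$ in both cases. The corresponding statements for $\ms L_+$ follow by reversing time and replacing $b$ by $-b$, which preserves the action. In particular,
\begin{equation}\label{exc}
\text{the non-slow characteristics lie in submanifolds of $\ms L_\pm$ of positive codimension.}
\end{equation}

Let $\mf c(x,y)=\eta_x\cdot\zeta_y$. If the exponent with real part $\nu$ is real, then $\mf c(x,y+t)=e^{-\nu t}\mf c(x,y)$ for $t\in\bb G$. If it is not, and $\eta_x,\zeta_y\ne0$, then $e^{\nu t}\mf c(x,y+t)$ is a non-zero trigonometric function of $t\in\bb G$ with mean zero. Therefore, when $\eta_x,\zeta_y\neq0$,
\begin{equation}\label{sign}
\liminf_{t\to\infty}e^{\nu t}\mf c(x,y+t)\ge0\quad\Longrightarrow\quad\text{the exponent is real and }\mf c(x,y)>0\;.
\end{equation}

\begin{lemma}\label{l-exc}
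In both cases, $\rho(x,y)=\mf c(x,y)+o(e^{-\nu\ell})$ as $\ell\to\infty$, uniformly in $x\in\ms C'$ and $y\in\ms W$.
\end{lemma}

\begin{proof}
Consider the arc from $x$ to $y$ in Case 1, and to $y^*$ in Case 2. At its end, $q$ has no component in the growing bundle of $q'=-\widetilde M^{\mathsf T}q$. Indeed, in Case 1 there is no such bundle, and in Case 2 minimality on the fiber means that $\pi$ annihilates $E^s$. Write the variation of constants formula, integrating the decaying components from $\theta_x$ and the growing ones from $\theta_y$. By \eqref{decay}, the perturbation in \eqref{qeq} has integral $O(r)$. Hence $|q(\theta)|\le Ce^{-\nu(\theta-\theta_x)}$.

Insert this bound and \eqref{decay} in the same formula. The faster components of $q(\theta_y)$ are $e^{-\nu\ell}[O(|\xi_y|)+o(1)]$. The leading component differs by $e^{-\nu\ell}O(e^{-cu}+|\xi_y|)$ from the linear evolution of its value at $\theta_x+u$. For fixed $u$, this value converges as $\ell\to\infty$ to the one along $\ms L_-$. Letting $\ell\to\infty$ and then $u\to\infty$, we get
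\begin{equation}\label{qend}
q(\theta_y)\;=\;\eta_x(\theta_y)+e^{-\nu\ell}\,[\,O(|\xi_y|)+o(1)\,]\;.
\end{equation}

In Case 1, $\partial_\xi\rho=q(\theta_y)$ and $b_+\cdot\nabla\rho=-|\nabla\rho|^2$. In Case 2, extend $\rho(x,\cdot)$ as a constant on each fiber. It then touches $S(x,\cdot)-\phi_-(x)$ from below at $y^*$. So, at this point, $\partial_\xi\rho=q(\theta_y)$ and $b\cdot\nabla\rho=-|\nabla\rho|^2$. Moreover $y^*-y\to0$, and $b=b_+$ on $\ms W$. Thus in both cases
\begin{equation}\label{cons}
b_+\cdot\nabla\rho\;=\;o(e^{-\nu\ell})\quad\text{on }\ms W\;.
\end{equation}
Since $\rho\to0$ as $\ell\to\infty$, integrating \eqref{cons} along the axis gives $\rho=o(e^{-\nu\ell})$ there.

Now let $y'=(\theta',\xi')$ be the point of the $b_+$-orbit of $y$ with $\theta'=\theta_y-u$. Then $\xi'=\zeta_y(\theta')+o(e^{-\nu u})$ as $u\to\infty$. For fixed $u$, \eqref{cons} gives $\rho(x,y)=\rho(x,y')+o(e^{-\nu\ell})$. Integrating \eqref{qend} from the axis to $y'$,
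\begin{equation*}
\rho(x,y')\;=\;\eta_x(\theta')\cdot\xi'+O\big(e^{-\nu(\ell-u)}|\xi'|^2\big)+o(e^{-\nu\ell})\;.
\end{equation*}
As $|\xi'|\le Ce^{-\nu u}$, it remains to let $\ell\to\infty$ and then $u\to\infty$.
\end{proof}

\section{Minimizers and rough estimates}\label{s5}

\subsection{A Lyapunov function}

\begin{lemma}\label{l-lya}
There is a smooth function $f$ such that $H(x,\nabla f)\le-c\dist(x,Z)^2$ on $\bb T^d$, and $\Delta f<0$ on every critical element which is not an attractor.
\end{lemma}

\begin{proof}
By Meyer's theorem \cite{me}, there is a smooth $f$, with $\nabla f=0$ on $Z$, such that $b\cdot\nabla f\le-c\dist(\cdot,Z)^2$. Let $z$ be a non-attractor, and let $f_z=f(z)+\delta\phi_+-\phi_-$ near $z$. Then $b\cdot\nabla f_z=-\delta|\nabla\phi_+|^2-|\nabla\phi_-|^2$ satisfies a bound of the same form, and $\Delta f_z<0$ on $z$ if $\delta$ is small.

Replace $f$ by $f+\chi(f_z-f)$, where $\chi$ is a cut-off function of $\varrho=\dist(\cdot,z)$, equal to $1$ near $z$, with $\varrho|\chi'(\varrho)|$ uniformly small. Since $b\cdot\nabla\varrho=O(\varrho)$ and $f_z-f=O(\varrho^2)$, the bound on $b\cdot\nabla f$ persists. Finally, multiply $f$ by a small constant.
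\end{proof}

Since $|v-b|^2/4\ge p\cdot v-H(x,p)$, every path from $x$ to $y$ satisfies
\begin{equation}\label{lya}
I(\gamma)\;\ge\;f(y)-f(x)+c\int\dist(\gamma(t),Z)^2\,dt\;.
\end{equation}
A loop of bounded action needs a definite time to cross a given region away from $Z$. Therefore,
\begin{equation}\label{loop}
\Phi(x,y)+\Phi(y,x)\;>\;0\quad\text{unless $x=y$, or $x,y$ lie on the same critical element.}
\end{equation}

\subsection{Minimizers}
Let $x$ and $y$ be points outside $Z$, or critical elements. A \emph{minimizer} from $x$ to $y$ is a finite sequence of characteristics, called pieces, which leads from $x$ to $y$ with total action $\Phi(x,y)$, and in which each piece but the last converges to the critical element from which the next one issues. Let
\begin{equation*}
\ms M(x,y)\;=\;\{w:\Phi(x,w)+\Phi(w,y)=\Phi(x,y)\}\;.
\end{equation*}

\begin{lemma}\label{l-min}
Minimizers exist, and the compact set $\ms M(x,y)$ is the union of their closures. Their pieces are injective and avoid $Z$. If $w$ is an interior point of a piece of a minimizer from $x$ to $y$, then every minimizer from $w$ to $y$ starts along this piece, and every minimizer from $x$ to $w$ ends along it. If the piece issues from a critical element, $w$ is not conjugate.
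\end{lemma}

\begin{proof}
By \eqref{lya}, the paths of a minimizing sequence spend a bounded time outside any neighborhood of $Z$. Extract locally uniform limits of their successive time translates. The limits minimize $I$ with free time, so they are characteristics. At an infinite end they converge to a critical element by \eqref{lya}, and $p\to0$ because the action is finite. By \eqref{loop} no critical element occurs twice, so there are finitely many pieces. Lower semicontinuity shows that they form a minimizer.

If $w\in\ms M(x,y)$, the concatenation of minimizers from $x$ to $w$ and from $w$ to $y$ has least action, and hence has no corner. This gives the claims on $\ms M(x,y)$ and on continuation. Injectivity follows from \eqref{loop}. A piece cannot meet a zero, where $H=0$ forces $p=0$. It cannot meet a closed orbit, since inserting one turn would create a corner. Finally, a piece issuing from $z$, started at a point close to $z$, minimizes $\phi_+(\text{initial point})+I$, because $\phi_+\ge\Phi(z,\cdot)$. Jacobi's necessary condition excludes interior conjugate points.
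\end{proof}

In particular, $\Phi(w,z')=0$ exactly when $w\in W^s(z'')$ for some $z''\succeq z'$. The chains of Section \ref{s3} are obtained from minimizers by deleting the orbits of $b$. No instanton ends at an attractor, since $\phi_-=0$ there.

\begin{lemma}\label{l-dir}
Near an attractor $a$, $V=V(a)+\Phi(a,\cdot)$. If $V(a)+\Phi(a,x)=V(x)$, then $\ms M(a,x)$ contains no attractor other than $a$. If $a\to a'$ is an edge of an optimal tree, then $\ms M(a,a')$ contains no third attractor.
\end{lemma}

\begin{proof}
Let $a'\ne a$. Add the edge $a'\to a$ to an optimal $a'$-tree, and delete the edge leaving $a$. This shows that $V(a)<V(a')+\Phi(a',a)$, which gives the first two claims.

Suppose that $\Phi(a,a')=\Phi(a,a'')+\Phi(a'',a')$ for a third attractor $a''$. If the path of the tree from $a''$ to the root avoids $a$, replace $a\to a'$ by $a\to a''$. Otherwise, make this change and also replace the edge leaving $a''$ by $a''\to a'$. In both cases we get a cheaper tree with the same root.
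\end{proof}

\subsection{Exponential bounds}
For each attractor let $B_a=\{\phi_+\le r_0\}$, with $r_0$ small. The drift points strictly into $B_a$. Let $\Omega=\bb T^d\setminus\bigcup_aB_a$, let $\tau$ be the exit time from $\Omega$, and let $G$ be the Green function of $\Omega$.

\begin{lemma}\label{l-rough}
We have $\bb E_x[\tau]\le C/\e$. The probability of hitting a compact set $K$ from $x$, no later than $\tau$, is $\preceq e^{-\min_K\Phi(x,\cdot)/\e}$. For $y$ in a compact subset of $\Omega$ and $x$ away from $y$, $G(x,y)\preceq e^{-\Phi(x,y)/\e}$.
\end{lemma}

\begin{proof}
The first claim holds because $L_\e f\le-c\e$ on $\Omega$.

Fix $x$ and $\delta>0$. The function $\Phi(x,\cdot)$ satisfies $H\le0$ almost everywhere. Compose it with a non-decreasing $1$-Lipschitz function which is $\delta$-close to the identity and constant near each value $\Phi(x,z)$. This preserves the inequality. Then mollify, to obtain a smooth $v_1$ which is locally constant on a fixed neighborhood of $Z$, and for which $\sup H(\cdot,\nabla v_1)$ is as small as we wish. By convexity, $v=(1-\delta)v_1+\delta f$ satisfies $H(\cdot,\nabla v)\le-c\dist(\cdot,Z)^2$, and $\Delta v<0$ on $Z\cap\Omega$. Hence, for small $\e$,
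\begin{equation*}
L_\e e^{v/\e}\;=\;\big[\e^{-1}H(\cdot,\nabla v)+\Delta v\big]\,e^{v/\e}\;\le\;-\,c\,e^{v/\e}\quad\text{on }\Omega\;.
\end{equation*}
Optional stopping gives the second claim, as well as $\int G(x,y)e^{v(y)/\e}dy\le Ce^{v(x)/\e}$. Harnack's inequality turns the latter into the third claim. The bounds are uniform, since the same $v$ serves for all points close to $x$.
\end{proof}

If $D\subset\Omega$ is a smooth open set and $L_\e^\dagger u=0$ in $D$, then $u(y)=\int_{\partial D}\e|\nabla_xG_D(x,y)|\,u(x)\,dx$. Since $G_D\le G$, the boundary gradient estimate gives
\begin{equation}\label{poi}
\e\,|\nabla_xG_D(x,y)|\;\preceq\;e^{-\Phi(x,y)/\e}\;,\qquad x\in\partial D\;,
\end{equation}
for $y$ in compact subsets of $D$.

\section{Crossing the critical elements}\label{s6}

We take the neighborhoods $U=U_z$ disjoint. For each non-attractor $z$, fix a cut-off $\chi_z$ which is a non-increasing function of $\phi_++\phi_-$, equals $1$ near $z$, and has a small support in $U'_z$. By Lemma \ref{l-lya}, we may assume that each point $w$ of this support with $\Phi(z,w)=0$ lies in $W^u_{\rm loc}(z)$, and each one with $\Phi(w,z)=0$ in $W^s_{\rm loc}(z)$. We say that a half characteristic is \emph{close to} $z$ if it lies in the interior of $\{\chi_z=1\}$. In the next statement, $\phi_-$ refers to $z$ and $\phi_+$ to $z'$.

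\begin{proposition}\label{p-cross}
Let $\gamma$ be the final part of an instanton ending at $z$. Assume that it starts at $x_0$ and is close to $z$. Let $z'=z$ or $z'\prec z$.
\begin{enumerate}
\item Suppose that $z'$ is not an attractor. Let $\gamma'$ be a slow characteristic from $z'$ to a point $y_0$, close to $z'$. If every minimizer from $x_0$ to $y_0$ starts with $\gamma$ and ends with $\gamma'$, then, near $(x_0,y_0)$,
\begin{equation*}
G(x,y)\;\simeq\;\e^{\beta(z,z')-(d-1)/2}\,e^{-[\phi_-(x)+\phi_+(y)]/\e}\;.
\end{equation*}
\item Suppose that $z'$ is an attractor. If every minimizer from $x_0$ to $z'$ starts with $\gamma$, then, near $x_0$,
\begin{equation*}
\bb P_x[X(\tau)\in B_{z'}]\;\simeq\;\e^{\beta(z,z')+n(z')/2-(d-1)/2}\,e^{-\phi_-(x)/\e}\;.
\end{equation*}
\end{enumerate}
\end{proposition}

The hypotheses imply that $\Phi(x_0,z')=\phi_-(x_0)$ and, in (1), that $\Phi(z,y_0)=\phi_+(y_0)$ and $\Phi(x_0,y_0)=\phi_-(x_0)+\phi_+(y_0)$.

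\subsection{One critical element}

\begin{proof}[Proof of Proposition \ref{p-cross}(1) for $z'=z$]
The set $\ms M(x_0,y_0)$ does not meet $\partial U$. By Lemma \ref{l-rough} and the strong Markov property, $G-G_U$ is negligible near $(x_0,y_0)$.

Fix lifts of $x_0$ and $y_0$ to $\ms C$. As $S\ge\Phi$, we have $\rho_1(x_0,y_0+t)\ge0$. Both characteristics are slow. So Lemma \ref{l-exc} and \eqref{sign}, in Case 1, show that the leading exponent is real and that $\mf c(x_0,y_0)>0$. Thus $\rho_1(x,y+t)\ge ce^{-\kappa t}$ for $(x,y)$ near $(x_0,y_0)$ and $t\ge t_0$, with $t_0$ large.

Since no minimizer has finite duration, $\Phi_T(x_0,y_0)>\Phi(x_0,y_0)$ for all $T$. By \eqref{k3}, the range $t\le t_0$ in \eqref{GU} is negligible on a smaller neighborhood. By \eqref{k1}, so is the range $t\ge s^2/2$. In the remaining range, put $u=t-s/\kappa$, so that $e^{-\kappa t}=\e\,e^{-\kappa u}$. By \eqref{k2}, Lemma \ref{l-exc} and dominated convergence,
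\begin{equation}\label{one}
\begin{aligned}
G(x,y)\;=\;[1+o(1)]\;&\e^{\Lambda/\kappa-n/2}\,e^{-[\phi_-(x)+\phi_+(y)]/\e}\\
&\times\,A_-(x)A_+(y)\int_{\bb G-s/\kappa}e^{-\Lambda u}\exp\{-\mf c(x,y)e^{-\kappa u}\}\,du\;.
\end{aligned}
\end{equation}
The second line is an amplitude.
\end{proof}

\subsection{The outgoing current}
From now on $z\succ z'$, and we use Case 2 of Lemma \ref{l-exc}. Write $\chi=\chi_z$, $\lambda=\lambda_+(z)$, and set
\begin{equation*}
J_x\;=\;[L^\dagger_\e,\chi]\,G_U(x,\cdot)\;,\qquad K\;=\;\{w\in\supp\nabla\chi:\Phi(z,w)=\Phi(w,z')=0\}\;,
\end{equation*}
where $[\cdot,\cdot]$ is the commutator. The set $K$ is a compact subset of $W^u_{\rm loc}(z)$. For large $t\in\bb G$, the minimizers of $S(x,\cdot+t)$ on the fibers form a manifold $\ms N_t$, which converges to $W^u_{\rm loc}(z)$ in $C^1$ as $t\to\infty$.

\begin{asser}\label{a-sign}
The exponent with real part $\lambda$ is real, and $\mf c(x_0,w)>0$ for all $w\in K$.
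\end{asser}

\begin{proof}
Let $w\in\ms W\cap W^s(z'')$ with $z\succ z''\succeq z'$. By transversality, $\ms N_t$ meets $W^s(z'')$ on the fiber of a point $w_t\in\ms W$ which tends to $w$. From the intersection point, $z'$ is reached at no cost. Since $\Phi(x_0,z')=\phi_-(x_0)$, this forces $\rho_2(x_0,w_t+t)\ge0$. By Lemma \ref{l-exc}, $\liminf_te^{\lambda t}\mf c(x_0,w+t)\ge0$. As $\eta_{x_0}\ne0$, \eqref{sign} gives the conclusion whenever $\zeta_w\neq0$.

Suppose that $\zeta_w=0$. By ({\bf H2}), the restriction of $\zeta$ to $\ms W\cap W^s(z'')$ is a submersion at $w$. It therefore takes two opposite non-zero values, which contradicts what we just proved.
\end{proof}

Cover $K$ by finitely many small balls and lift each of them to $\ms C'$. For a point $w$ of such a ball, let $\bar w$ be the point of $W^u_{\rm loc}$ on its fiber, and let $\sqrt\e\,v$, $v\in\bb R^{n-k}$, be its displacement from $\ms N_t$ along the fiber. Let $Q_{\bar w}$ be half the Hessian of $\phi_+$ on the fiber, and put $u=t-s/\lambda$. By Lemma \ref{l-exc} and Assertion \ref{a-sign}, for $x$ near $x_0$ and $t\ge t_0$,
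\begin{equation*}
\e^{-1}[S(x,w+t)-\phi_-(x)]\;\ge\;c\,e^{-\lambda u}+c\,|v|^2\;.
\end{equation*}
For bounded $(u,v)$, the left-hand side is $\mf c(x,\bar w)e^{-\lambda u}+Q_{\bar w}(v)+o(1)$.

No point of $K$ is reached from $x_0$ by a minimizer of finite duration. Hence, once $t_0$ is chosen, \eqref{k3} shows that the times $t\le t_0$ contribute $O(e^{-[\phi_-(x)+c]/\e})$ to $J_x$, for $x$ near $x_0$ and on a small neighborhood of $K$. Take non-negative smooth functions $\psi$, each supported in this neighborhood and in one ball, whose sum is $1$ near $K$. By (E1),
\begin{equation*}
[L_\e^\dagger,\chi]\,g\;=\;-\,[(b+2\nabla S)\cdot\nabla\chi+o(1)]\,g
\end{equation*}
in the range of \eqref{k2}. On $W^u_{\rm loc}$ we have $\nabla\phi_+=0$ and $b\cdot\nabla\phi_-=|\nabla\phi_-|^2$, so that $b\cdot\nabla\chi\le0$. Proposition \ref{p-ker} therefore gives, for each $\psi$,
\begin{equation}\label{out}
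e^{\phi_-(x)/\e}\,\psi(w)\,J_x(w)\;=\;\e^{\Lambda/\lambda-n/2}\int_{t\in\bb G\cap[t_0,s^2/2]}P_\e(u,\bar w,v)\,dt\;+\;O(\e^\infty)\;,
\end{equation}
where
\begin{equation}\label{dom}
|P_\e|\;\le\;C\exp\{-\Lambda u-c\,e^{-\lambda u}-c\,|v|^2\}\;,
\end{equation}
and $P_\e$ converges locally uniformly to
\begin{equation*}
P\;=\;\big(\psi\,|b\cdot\nabla\chi|\,A_+\big)(\bar w)\,A_-(x)\,\exp\{-\Lambda u-\mf c(x,\bar w)e^{-\lambda u}-Q_{\bar w}(v)\}\;.
\end{equation*}
For fixed $t$, we have $dw=\e^{(n-k)/2}\,d\bar w\,dv$, up to a bounded positive Jacobian which converges when $(u,v)$ stays bounded.

\begin{proof}[Proof of Proposition \ref{p-cross}(2)]
The function $\mf h(w)=\bb P_w[X(\tau)\in B_{z'}]$ is $L_\e$-harmonic. Testing it against $L_\e^\dagger(\chi G_U(x,\cdot))$ gives $\mf h(x)=\int J_x\mf h\,dw$. By Lemma \ref{l-rough},
\begin{equation*}
J_x(w)\,\mf h(w)\;\preceq\;e^{-[\Phi(x,w)+\Phi(w,z')]/\e}\;.
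\end{equation*}
Since $\ms M(x_0,z')\cap\supp\nabla\chi=K$, only a neighborhood of $K$ contributes, and we may use \eqref{out}.

By transversality, almost every point of $W^u(z)$ lies in the basin of an attractor. Near such a point, $\mf h$ tends uniformly to $1$ if this attractor is $z'$, and to $0$ otherwise. Dominated convergence gives $\mf h(x)\simeq\e^{\Lambda/\lambda-k/2}e^{-\phi_-(x)/\e}$. The amplitude is the sum over $\psi$ of the integrals of $P$ over $u\in\bb G-s/\lambda$, $v$, and $\bar w\in W^s(z')$. It is positive because $W^u(z)\cap W^s(z')$ is a non-empty invariant open subset of $W^u(z)$.
\end{proof}

\subsection{Two critical elements}
When $z'$ is not an attractor, the outgoing current must hit a tube of width $\sqrt\e$ around $W^s(z')$. On its way it may linger near intermediate saddles. The next lemma shows that long delays carry little mass.

The noise being additive, \eqref{sde} defines a flow of diffeomorphisms $X_T$ for every continuous path $W$. We say that the noise is $\varsigma$-small if the increments of $\sqrt{2\e}\,W$ over intervals of length at most $1$ are bounded by $\varsigma$. For a point $w$ of a critical element $z$, the \emph{unstable disc} of $w$ is the $k(z)$-dimensional disc, of small fixed radius, formed by the points whose backward orbit is asymptotic to that of $w$. These discs foliate a neighborhood of $z$ in $W^u(z)$ smoothly. We may assume that this neighborhood lies in $U'_z$ and contains $W^u_{\rm loc}\cap\supp\chi_z$. Given $\varsigma_z>0$, a \emph{$z$-disc} is a disc which is $\varsigma_z$-close in $C^1$ to an unstable disc of $z$.

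\begin{lemma}\label{l-tube}
Let $z'$ be a non-attractor, $O\subset U'_{z'}$ a closed ball, and $\Xi_0:O\to\bb R^{k(z')}$ a submersion whose zero set is $O\cap W^s_{\rm loc}(z')$. There are positive constants $\varsigma_z$, $\varsigma$, $c$, $C$ with the following property. If $D$ is a $z$-disc for some $z$, the noise is $\varsigma$-small, and $\|\Xi-\Xi_0\|_{C^1}\le\varsigma$, then for all $T,\delta>0$,
\begin{equation*}
\operatorname{vol}_D\{w\in D:X_T(w)\in O\,,\ |\Xi(X_T(w))|\le\delta\}\;\le\;C\,e^{-cT}\,\delta^{k(z')}\;.
\end{equation*}
\end{lemma}

The proof is given at the end of the section.

\begin{proof}[Proof of Proposition \ref{p-cross}(1) for $z'\prec z$]
Primes refer to $z'$, and $\lambda'=\lambda_-(z')$. Let $J'_y=[L_\e,\chi_{z'}]\,G_{U_{z'}}(\cdot,y)$. By uniqueness for the Dirichlet problem in $\Omega$,
\begin{equation*}
G(x,\cdot)\;=\;\chi\, G_U(x,\cdot)+\int J_x(w)\,G(w,\cdot)\,dw\;,
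\end{equation*}
and a symmetric identity holds at $z'$. Hence
\begin{equation}\label{two}
G(x,y)\;=\;\iint J_x(w)\,G(w,w')\,J'_y(w')\,dw\,dw'\;.
\end{equation}
By Lemma \ref{l-rough}, only points $w$, $w'$ near $\ms M(x_0,y_0)$ contribute. Thus $w$ is near $K$, and $w'$ is near $K'=\{w'\in\supp\nabla\chi_{z'}:\Phi(z,w')=\Phi(w',z')=0\}$.

The estimates of Proposition \ref{p-ker} have the same form in $x$ and in $y$, and the action is invariant under time reversal. So \eqref{out} and \eqref{dom} have counterparts for $e^{\phi_+(y)/\e}\psi'J'_y$. They involve the factor $\e^{\Lambda'/\lambda'-n'/2}$ and profiles $P'_\e(u',\bar w',v')\to P'$. Here $\sqrt\e\,v'=\Xi(w')\in\bb R^{k'}$ is the displacement from a manifold $\ms N'_{t'}$ close to $W^s_{\rm loc}(z')$. As $t'\to\infty$, $\Xi$ converges in $C^1$ to the displacement $\Xi_0$ from $W^s_{\rm loc}(z')$. The remainders $O(\e^\infty)$ are harmless, since all other factors are polynomially bounded and $\int G(w,w')\,dw'\le C/\e$.

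Write $\int G(w,w')\varphi(w')\,dw'=\int_0^\infty\bb E[\varphi(X_T(w));\,T<\tau]\,dT$. By the Markov property and Lemma \ref{l-rough}, the times $T>\e^{-2}$ contribute $O(\e^\infty)$. So do the exceptional event of (E4) and the range $|v|>\e^{-1/4}$. Up to these errors, $e^{[\phi_-(x)+\phi_+(y)]/\e}G(x,y)$ is a finite sum, over $\psi$ and $\psi'$, of terms
\begin{equation}\label{block}
\e^{\Lambda/\lambda+\Lambda'/\lambda'+(k'-k-n')/2}\;\bb E\int dT\,dt\,dt'\,dv\;\Big\{\e^{-k'/2}\int P_\e\,P'_\e\,\mathbf 1\{T<\tau\}\,d\bar w\Big\}\;,
\end{equation}
where $P'_\e$ is evaluated at $w'=X_T(w)$ and the Jacobian is included in $d\bar w$.

Fix $T$, and let $u$, $u'$, $v$ stay bounded. Then $\bar w\mapsto\Xi(X_T(w))$ converges in $C^1$ to $\Xi_T$, the composition of $\Xi_0$ with the time $T$ flow of $b$. By ({\bf H1}), $\Xi_T$ is a submersion at its zeros, and the corresponding orbits stay away from the sets $B_a$. By the coarea formula, the expression in braces is
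\begin{equation}\label{coarea}
\int_{\{\Xi_T=0\}}\frac{P\,\int P'\,dv'}{\operatorname{Jac}\Xi_T}\;+\;o(1)\;.
\end{equation}

For the domination, choose $t_0$ large, after the balls covering $K'$ have been fixed. For $t,t'\ge t_0$ and $|v|\le\e^{-1/4}$, the map $\bar w\mapsto w$ sends each unstable disc onto a $z$-disc $D$, and Lemma \ref{l-tube} applies. Integrating its estimate in $\delta$ gives
\begin{equation*}
\e^{-k'/2}\int_D\mathbf 1\{X_T\in O\}\,\exp\{-c\,|\Xi\circ X_T|^2/\e\}\;\le\;C\,e^{-cT}\;.
\end{equation*}
By \eqref{dom} and its counterpart, the expression in braces is therefore bounded by
\begin{equation*}
C\exp\{-cT-\Lambda u-ce^{-\lambda u}-\Lambda'u'-ce^{-\lambda'u'}-c|v|^2\}\;.
\end{equation*}
We may thus replace it by the main term of \eqref{coarea}. The resulting integral is continuous in $x$, $y$, and in the classes of $s/\lambda$ and $s/\lambda'$ modulo the two groups. After summation over $\psi$ and $\psi'$ it is positive, because there is an orbit of $b$ from $z$ to $z'$. Finally, the power of $\e$ in \eqref{block} is $\beta(z,z')-(d-1)/2$.
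\end{proof}

\begin{proof}[Proof of Lemma \ref{l-tube}]
Let $\Upsilon_z(T)$ be the supremum of the volume in question, divided by $\delta^{k(z')}$, over all $\delta$, $z$-discs, $\varsigma$-small noises and maps $\Xi$. On bounded time intervals, $X_T$ is $C^1$-close to the flow of $b$ if $\varsigma$ is small. We argue by induction on the order $\succ$. The constant $\varsigma_z$ is chosen after those of the elements below $z$, and $\varsigma$ is chosen last.

If $z$ is an attractor, a $z$-disc is a point close to $z$. It never reaches $O$, so $\Upsilon_z=0$.

Let $z$ be a non-attractor. By the graph transform \cite{hps}, there is a time $T_0$, independent of $\varsigma_z$, with the following property. If $\varsigma_z$ is small and $\varsigma\ll\varsigma_z$, then $X_{T_0}$ maps a central part of each $z$-disc onto a $z$-disc, with Jacobian at least $2$. This part contains a neighborhood of the center of fixed size. It contributes at most $\Upsilon_z(T-T_0)/2$.

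Each point $y$ of an unstable disc outside this neighborhood lies in $W^s(z'')$ for some $z''\prec z$. The disc is transversal to $W^s(z'')$, since $W^u(z)$ is, and since $b$ is tangent to $W^s(z'')$. Choose a subdisc through $y$ of dimension $k(z'')$, transversal to $W^s(z'')$. By the inclination lemma \cite{pm,hps}, its image at some time $T_y$ contains a $z''$-disc, with room to spare, which has the image of $y$ in its interior. This remains true for nearby parallel subdiscs, for nearby discs, and for small noise. By Fubini's theorem, a neighborhood of $y$ in $D$ contributes at most $C\Upsilon_{z''}(T-T_y)$. By compactness, finitely many such neighborhoods cover the non-central part of every $z$-disc, if $\varsigma_z$ is small. Hence there is $T_1\ge T_0$, independent of $\varsigma_z$, such that
\begin{equation*}
\Upsilon_z(T)\;\le\;\tfrac12\,\Upsilon_z(T-T_0)+C\max_{z''\prec z}\;\sup_{T-T_1\le T'\le T}\Upsilon_{z''}(T')\;,\qquad T\ge T_1\;.
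\end{equation*}
For $T\le T_1$, transversality and compactness show that $\Xi\circ X_T$ is uniformly a submersion on $D$ near its zeros, once $\varsigma_z$ and $\varsigma$ are small. So $\Upsilon_z$ is bounded on $[0,T_1]$. The last inequality and the induction hypothesis then give exponential decay.
\end{proof}

\section{The stationary state}\label{s7}

\subsection{Near an attractor}
Let $\mu_a=\mu_\e(B_a)$.

\begin{lemma}\label{l-att}
Near an attractor $a$, $m_\e/\mu_a\simeq\e^{-n(a)/2}e^{-\phi_+/\e}$.
\end{lemma}

\begin{proof}
Lift $m_\e$ to the cylinder of $a$, on which $\phi_-=0$ and $\Lambda=0$. Let $\chi=\chi_1(\xi)\chi_2(\theta)$, where $\chi_1$ is a cut-off in $\ms C'$ equal to $1$ near the axis. The function $\chi_2$ increases strictly from $0$ to $1$ on an interval ending at $-s^2/2$, whose length is fixed and exceeds the period, if there is one. For $y$ near the axis with bounded $\theta_y$,
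\begin{equation*}
m_\e(y)\;=\;\int m_\e(x)\,\big([L_\e,\chi]\,g(\cdot,y)\big)(x)\,dx\;.
\end{equation*}
There is no boundary term, since $g(x,y)$ decays exponentially as $\theta_x\to+\infty$.

By Lemma \ref{l-dir}, $V\ge V(a)+c$ on $\supp\nabla\chi_1$. By \eqref{ldp}, \eqref{k1} and \eqref{k3}, the terms containing a derivative of $\chi_1$ are thus $\preceq e^{-[V(a)+c]/\e}$. For $y$ near $a$, this is negligible compared with $m_\e(y)$. In the other terms $\ell\sim s^2/2$, so that $\rho_1=o(\e)$ and $\e\nabla_xg=o(g)$. By \eqref{k2}, they add up to
\begin{equation*}
[1+o(1)]\,\e^{-n/2}A_+(y)\,e^{-\phi_+(y)/\e}\int m_\e\,\chi_1\,A_-\,(b\cdot\nabla\chi_2)\,dx\;.
\end{equation*}
Here we used that the last integral is comparable to $\int_U\chi_1\,d\mu_\e$. It does not depend on $y$. Integrating in $y$ over $B_a$ shows that it is asymptotic to a constant multiple of $\mu_a$.
\end{proof}

\subsection{Propagation}
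Let $u_a$ solve $L_\e^\dagger u_a=0$ in $\Omega$, with $u_a=m_\e/\mu_a$ on $\partial B_a$ and $u_a=0$ on the rest of $\partial\Omega$. By \eqref{poi} and Lemma \ref{l-att}, on compact subsets of $\Omega$,
\begin{equation}\label{dec}
m_\e\;=\;\sum_a\mu_a\,u_a\;,\qquad u_a\;\preceq\;e^{-\Phi(a,\cdot)/\e}\;.
\end{equation}

\begin{proposition}\label{p-prop}
Let $x\notin Z$, and assume that $\ms M(a,x)$ contains no attractor other than $a$. Suppose that all minimizers from $a$ to $x$ have the same last piece $\gamma'$, which issues from $z'$, is slow, and has a non-conjugate endpoint. Let $\phi$ be the function whose gradient describes $\ms L_+(z')$ near this endpoint, with $\phi(x)=\Phi(a,x)$. If $r_0$ is small, then, near $x$,
\begin{equation}\label{ua}
u_a\;\simeq\;\e^{\beta_*(a,z')-n(a)/2}\,e^{-\phi/\e}\;.
\end{equation}
The amplitude satisfies $\frac d{dt}\log F=-(\dv b+\Delta\phi)$ along the orbits of $b+2\nabla\phi$.
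\end{proposition}

\begin{proof}
Choose $r_0$ so that $x\in\Omega$, and so that $\ms M(a,x)$ meets the sets $B_{a'}$ only in initial parts of first pieces. By Lemma \ref{l-min}, $\phi$ extends smoothly along $\gamma'$. Along its initial part, $\phi=\Phi(a,z')+\phi_+$. We argue by induction on $\Phi(a,z')$.

\smallskip\noindent{\it Step 1: a point of $\gamma'$ near $z'$.} If $z'=a$, let $y_0$ be the point where $\gamma'$ crosses $\partial B_a$. By Lemma \ref{l-att}, \eqref{ua} holds on $\partial B_a$ near $y_0$.

Otherwise, take an interior point $y_0$ of $\gamma'$ such that the part of $\gamma'$ before $y_0$ is close to $z'$. Along minimizers from $a$, the function $\Phi(a,\cdot)$ increases strictly where $p\neq0$, and is constant elsewhere. There are finitely many instantons. So, for small $\delta$, the set
\begin{equation*}
\ms M(a,y_0)\,\cap\,\{\,\delta\le\Phi(a,z')-\Phi(a,\cdot)\le2\delta\,\}
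\end{equation*}
consists of disjoint segments, one on each instanton $\gamma$ which is the last one of a chain from $a$ to $z'$. These segments approach the ends of the instantons as $\delta\to0$. Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ near the part of $\ms M(a,y_0)$ after the segments, equal to $0$ near the part before them, and non-decreasing along them. For $y$ near $y_0$,
\begin{equation}\label{cut}
u_a(y)\;=\;-\int\big([L^\dagger_\e,\chi]\,u_a\big)(w)\;G(w,y)\,dw\;.
\end{equation}
By \eqref{dec} and Lemma \ref{l-rough}, only a neighborhood of the segments contributes.

Consider one segment, on an instanton $\gamma$ from $z''$ to $z$. By Lemma \ref{l-min} and ({\bf H3}), its points satisfy the hypotheses of the present proposition, and $\Phi(a,z'')<\Phi(a,z')$. So \eqref{ua} holds near the segment, with $z''$ in place of $z'$ and with some phase $\phi_\gamma$. By (E1),
\begin{equation*}
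-[L^\dagger_\e,\chi]\,u_a\;=\;[(b+2\nabla\phi_\gamma)\cdot\nabla\chi+o(1)]\,u_a\;.
\end{equation*}
Lemma \ref{l-min} also shows that Proposition \ref{p-cross}(1) applies to $G(w,y)$. The phase in $w$ is $\phi_\gamma+\phi_-$. It is at least $\Phi(a,z)$, being a sum of actions, and equality holds on $\gamma$. The kernel of its Hessian is the projection of $T\ms L_+(z'')\cap T\ms L_-(z)$, which by ({\bf H3}) is the tangent line of $\gamma$. Laplace's method in the transversal variables thus gives a factor $\e^{(d-1)/2}$. What remains is the integral of an amplitude against the probability measure $d\chi(\gamma(t))$. Hence the contribution of the segment is
\begin{equation*}
\simeq\;\e^{\beta_*(a,z'')+\beta(z,z')-n(a)/2}\,e^{-[\Phi(a,z')+\phi_+(y)]/\e}\;.
\end{equation*}
The minimum of $\beta_*(a,z'')+\beta(z,z')$ over the segments is $\beta_*(a,z')$. Summing, we obtain \eqref{ua} near $y_0$.

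\smallskip\noindent{\it Step 2: from $y_0$ to $x$.} Let $D\subset\Omega$ be a thin smooth tube around the part of $\gamma'$ from $y_0$ to $x$, with $x\in D$. We choose it so that $\partial D$ meets $\ms M(a,x)$ only at $y_0$, and transversally. This is possible since, by \eqref{loop}, $\gamma'$ avoids the compact set $\ms M(a,z')$. If $z'=a$, we let $\partial D$ agree with $\partial B_a$ near $y_0$.

By \eqref{poi} and \eqref{dec}, the boundary values of $u_a$ away from $y_0$ have a negligible effect near $x$. We may therefore multiply them by a cut-off equal to $1$ near $y_0$. The corresponding solution, multiplied by $e^{\phi/\e}$, solves \eqref{fk} with $\phi$ in place of $S$. It is thus given by the analogue of \eqref{fk2}, with $\sigma$ the exit time from $D$. All orbits of $-(b+2\nabla\phi)$ leave the tube in bounded time. Hence every exponential moment of $\sigma$ stays bounded as $\e\to0$. Started near $x$, the diffusion converges to such an orbit, which exits near $y_0$. This gives \eqref{ua} and the transport equation.
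\end{proof}

\subsection{The weights of the attractors}
For $a'\ne a$, let $R(a,a')=\int_{\partial B_{a'}}\e|\nabla u_a|$ be the flux of $u_a$ into $B_{a'}$.

\begin{lemma}\label{l-w}
If $r_0$ is small, then $\mu_a\simeq\e^{\omega(a)}e^{-V(a)/\e}$ for every attractor $a$.
\end{lemma}

\begin{proof}
Let $\chi$ equal $1$ near $B_{a'}$ and $0$ near the other sets $B_{a''}$. By Green's formula,
\begin{equation*}
R(a,a')\;=\;-\int\big([L^\dagger_\e,\chi]\,u_a\big)(w)\;\bb P_w[X(\tau)\in B_{a'}]\,dw\;.
\end{equation*}
Hence $R(a,a')\preceq e^{-\Phi(a,a')/\e}$. Suppose that $\ms M(a,a')$ contains no third attractor. Then we may repeat Step 1 above, with $\ms M(a,a')$ in place of $\ms M(a,y_0)$, and with part (2) of Proposition \ref{p-cross} in place of part (1). This gives
\begin{equation}\label{rate}
R(a,a')\;\simeq\;\e^{\beta_*(a,a')+[n(a')-n(a)]/2}\,e^{-\Phi(a,a')/\e}\;.
\end{equation}

The total flux of $u_a$ through $\partial\Omega$ vanishes, and so does the flux of $m_\e$ through $\partial B_a$. By \eqref{dec},
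\begin{equation*}
\sum_{a'\ne a}\mu_a\,R(a,a')\;=\;\sum_{a'\ne a}\mu_{a'}\,R(a',a)\;.
\end{equation*}
Consider the sum, over all $a$-trees, of the product of $R$ over the edges. By Lemma \ref{l-dir}, \eqref{rate} applies to all edges of optimal trees, and the other trees are exponentially negligible. So this sum is $\simeq\e^{\omega_0(a)}e^{-\ms T(a)/\e}$. In particular it is positive, and by the Markov chain tree theorem \cite[Chapter 6, \S3]{fw}, $\mu_a$ is proportional to it. It remains to note that $\sum_a\mu_a\to1$, since $V>0$ outside the attractors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $x\notin Z$. If $V(a)+\Phi(a,x)=V(x)$, the last piece of any minimizer from $a$ to $x$ is a ray. In particular, rays exist. If $V$ is differentiable at $x$, every ray ends with momentum $\nabla V(x)$, because the increment of $V$ along any path is at most its action, with equality along rays. So the ray is unique almost everywhere. The projections of the conjugate points form a null set by Sard's theorem, and those of the non-slow characteristics do by \eqref{exc}. Hence almost every point is regular.

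Let $x\in\ms R_z$. Since the ray is unique, $V(a)+\Phi(a,x)=V(x)$ holds exactly when $V(a)+\Phi(a,z)=V(z)$. By \eqref{dec} and Lemma \ref{l-w}, the attractors which do not satisfy this identity are negligible near $x$. To the others we apply Proposition \ref{p-prop}, as allowed by Lemma \ref{l-dir}. The phase $\psi=V(a)+\phi$ is the same for all of them. By Lemma \ref{l-w} and \eqref{alpha}, $m_\e\simeq\e^{\alpha(z)}e^{-\psi/\e}$ near $x$, and the amplitude solves the transport equation.

Comparing with \eqref{ldp}, we see that $V=\psi$ near $x$. So $V$ is smooth there. The ray to a nearby point $y$ is therefore the characteristic of $\ms L_+(z)$ through $(y,\nabla\psi(y))$. By continuity it is slow and its endpoint is not conjugate. Thus $\ms R_z$ is open. Finally, the local amplitudes agree on overlaps, since two almost periodic functions of $s$ whose ratio tends to $1$ are equal.
\end{proof}

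\begin{remark}\label{r-expl}\rm
Let us write the amplitude in the setting of \eqref{simple}, when $z$ is a zero. Let $x(t)$ and $y(t)$ be the orbits of $b_-$ and $b_+$ through $x$ and $y$. The proof of Proposition \ref{p-ker}, applied in each of the two variables, shows that at $\theta=0$
\begin{equation*}
A_-(x)A_+(y)=A_0\exp\Big\{-\int_0^\infty(\Delta\phi_--\Lambda)(x(t))\,dt-\int_{-\infty}^0(\dv b+\Delta\phi_+-\Lambda)(y(t))\,dt\Big\}\;.
\end{equation*}
The constant $A_0$ depends only on $Db(z)$, and the Ornstein--Uhlenbeck kernel gives $A_0^2=(2\pi)^{-d}\det\nabla^2(\phi_++\phi_-)(z)$. By \eqref{one} and \eqref{cut}, in which $\chi$ is arbitrary, for $y\in\ms R_z$ near $z$ and any point $x$ of the instanton near $z$,
\begin{equation}\label{expl}
F(y)\;=\;\frac{(2\pi)^{(d-1)/2}\,|b(x)|\,F(x)}{\sqrt{\det{}'\,\nabla^2(V+\phi_-)(x)}}\;A_-(x)A_+(y)\;\frac{\Gamma(\Lambda/\kappa)}{\kappa\;\mf c(x,y)^{\Lambda/\kappa}}\;\cdot
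\end{equation}
Here $\det'$ is the product of the non-zero eigenvalues, and $F(x)$ is obtained by transport from the value $(2\pi)^{-d/2}\sqrt{\det\nabla^2V(a)}$ at $a$. For $d=1$, the right-hand side reduces to $\sqrt{|b'(a)|\,b'(z)}/(2\pi|b(y)|)$, in agreement with \cite{ls}.

If $z$ is a closed orbit, the last fraction is replaced by the sum over $\bb G-s/\kappa$ in \eqref{one}. Up to non-zero factors, its Fourier coefficients in $s$ are values of the Gamma function. So $F$ does depend on $s$ in this case.
\end{remark}

\section{Generic drifts}\label{s8}

\begin{proof}[Proof of Theorem \ref{t2}]
The conditions on the exponents in ({\bf H2}) are open and dense among Morse--Smale drifts. Let $b$ satisfy them, and let $N$ be a small closed neighborhood of $Z$. Choose a separable Banach space $\ms B$ of smooth vector fields vanishing on $N$, continuously embedded in $C^\infty$, whose $C^1$-closure contains all the smooth fields supported outside $N$. For small $e\in\ms B$, the drift $b+e$ has the same critical elements as $b$, the same local manifolds $\ms L_\pm$, and the same exceptional submanifolds \eqref{exc}.

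Consider a long segment of an instanton of one of these drifts, which we still call $b$. We claim that the derivative in $e$ of its endpoint in phase space maps onto the tangent space of $\{H=0\}$. The perturbation of $H$ is $p\cdot e(x)$. By symplectic duality, it suffices to show that a solution $(\delta x,\delta p)$ of the linearized equations is a multiple of $(\dot\gamma,\dot p)$ if
\begin{equation*}
\int\big\{\delta p\cdot e(\gamma)+p\cdot De(\gamma)\,\delta x\big\}\,dt\;=\;0\quad\text{for all }e\in\ms B\;.
\end{equation*}
The curve $\gamma$ is injective, and $|\dot\gamma|=|b|\ne0$. We take $e$ supported near one of its points outside $N$. Since $p\neq0$, the fields which vanish on $\gamma$ show that $\delta x=\vartheta(t)\dot\gamma$ there, for some function $\vartheta$. An integration by parts then gives $\delta p=\frac d{dt}(\vartheta p)$. The equation $\delta\dot x=Db\,\delta x+2\delta p$ becomes $\dot\vartheta\,(\dot\gamma-2p)=0$, that is, $\dot\vartheta\,b=0$. So $\vartheta$ is constant, and the claim follows.

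Apply the parametric transversality theorem \cite{ar} on the open set where this derivative is onto. For $e$ in a residual set, $\ms L_+(z)$ and $\ms L_-(z')$ are transversal along every instanton. The same holds when either of them is replaced by an exceptional submanifold. The intersection then has dimension at most $0$ and cannot contain a curve. So all instantons are slow. The same theorem, applied to the flow of $b+e$ on $\bb T^d$, gives the transversality required in ({\bf H2}).

The transversal connections form countably many smooth branches over open subsets of $\ms B$. Along a branch, the derivative of the action in the direction $e$ is $-\int p\cdot e(\gamma)\,dt$. Two distinct instantons with the same ends are disjoint, by Lemma \ref{l-min}. Hence the difference of their actions has a non-zero derivative. Such pairs therefore occur only on a countable union of hypersurfaces of $\ms B$. This proves that the drifts with the required properties are dense.

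They also form a $G_\delta$. Indeed, near a given drift, the local manifolds and the maps $\eta$, $\zeta$ depend continuously on $b$. For $j\ge1$, consider the drifts which have an orbit violating ({\bf H2}), an instanton which is not slow or not transversal, or two instantons with the same ends at Hausdorff distance at least $1/j$. Here we only count curves which go from one fixed compact piece of local manifold to the other in time at most $j$, and instantons of action at least $1/j$. This set of drifts is closed: $\Phi(z,z')$ is upper semicontinuous in $b$, so a limit of such instantons is an instanton. The required properties hold exactly outside the union of these sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Consider the negative gradient of $-\sum_i\cos2\pi x_i$ for a Riemannian metric on $\bb T^d$. It has one attractor $a$. Since $d\ge2$, the metric can be chosen so that, at each of the other zeros, the eigenvalues have distinct moduli and $\Lambda/\kappa>\alpha_0+(d+1)/2$. It suffices to make one eigenvalue very small, a stable one if there is any. After a small change of the metric, the field is Morse--Smale \cite{pm}. All nearby drifts keep these properties, have real eigenvalues, and have no closed orbit. Among them, take $b$ in the residual set of Theorem \ref{t2}, and such that all the ratios $\Lambda/\kappa$ at non-attractors are irrational. This is again a residual condition.

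Among the non-attractors which minimize $\Phi(a,\cdot)$, let $z$ be maximal for $\succ$. A minimizer from $a$ to $z$ then meets no other zero, and so it is the unique instanton $\gamma$ from $a$ to $z$. By \eqref{simple}, $\alpha(z)$ is irrational and larger than $\alpha_0$. It remains to show that $\ms R_z\neq\varnothing$.

Fix a point $x_0$ of $\gamma$ near $z$, and let $\eta_0=\eta_{x_0}(\theta_{x_0})\ne0$, in Case 1. Let $y$ be close to $z$, in the open cone
\begin{equation*}
\eta_0\cdot(y-z)\;>\;\tfrac12\,|\eta_0|\,|y-z|\;.
\end{equation*}
As $y\to z$, the set $\ms M(a,y)$ accumulates only on the closure of $\gamma$. So every minimizer from $a$ to $y$ passes through a point $x$ near $x_0$, and stays in $U'_z$ afterwards. Suppose that this last part has a finite duration $\ell$. Then $\ell$ is large, because no minimizer from $x_0$ to $z$ has finite duration. This part is the arc of Lemma \ref{l-arc}, and its action is $\Phi(x,y)\le\phi_-(x)+\phi_+(y)$. Thus $\rho_1(x,y)\le0$.

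On the other hand, $\rho_1(x,\cdot)\ge0$ on the axis. Indeed, $H(\cdot,-\nabla\phi_-)=0$, so every path in $U_z$ from $x$ to $z$ has action at least $\phi_-(x)$. Integrating \eqref{qend} from the axis to $y$ gives $\rho_1(x,y)\ge c\,e^{-\kappa\ell}\,|y-z|>0$, which is a contradiction.

Hence the last piece of every minimizer from $a$ to $y$ issues from $z$. By Theorem \ref{t1}, almost every point of the cone near $z$ belongs to $\ms R_z$.
\end{proof}

\end{document}
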